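\documentclass[11pt,letterpaper]{amsart}
\usepackage[plainpages=false]{hyperref}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Tc}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
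\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\begin{document}
\title[Density of Smooth HYM Connections]{Density of Smooth Hermitian--Yang--Mills Connections on Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which singular Hermitian--Yang--Mills connections in complex dimension three are limits of smooth ones. For a compact connected semisimple gauge group $K$, we prove that every finite-energy connection with point singularities on a ball is such a limit, with no loss of energy, if and only if $\pi_4(K)=0$. This covers all simple groups except the symplectic ones. For every group, including the symplectic ones, the underlying holomorphic bundle is a limit of bundles with a single standard type of singularity. On a projective threefold, we show that the singularities of any generically trivial principal bundle can be removed by a deformation with bubbling along a curve. In particular, every stable reflexive sheaf on every projective threefold is an Uhlenbeck limit of stable vector bundles. The analogue of the local theorem fails in dimensions five and higher.
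\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks which singular Hermitian--Yang--Mills (HYM) connections in complex dimension three are limits of smooth ones. On a ball, all of them are limits without loss of energy exactly when the gauge group $K$ satisfies $\pi_4(K)=0$. On a projective threefold, bubbling along a curve removes even this obstruction: every stable reflexive sheaf lies in the Uhlenbeck boundary of a moduli space of smooth connections.

Two problems lead to this question.

\begin{enumerate}
\item The first is to describe the boundary of the moduli space of HYM connections, as required by the program of Donaldson, Thomas and Segal \cite{DT,DS}. By \cite{BS,Tian}, a boundary point consists of an admissible connection on a reflexive sheaf and an effective cycle of codimension two. On a projective manifold these limits form a compact complex space \cite{GSTW}. These results do not say which admissible connections occur.

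For rank two on threefolds, Chen \cite{Cb} studied the local third Chern class of a point singularity. He proved that its parity is the class in $\pi_4(\SU(2))=\Z/2$ of the bundle on the link. Hence an odd singularity cannot form away from the bubbling cycle. He also showed that every rank-two reflexive singularity deforms to copies of one model, called the simple singularity. In \cite{Ca} he constructed smoothings of several classes of singularities, and a local degeneration in which the simple singularity appears on a bubbling curve. We look for general existence theorems, and for arbitrary gauge groups.

\item The second is the approximation problem for Sobolev maps. Bethuel \cite{Be91} proved that, for $p<n$, smooth maps are dense in $W^{1,p}(B^n,N)$ if and only if $\pi_{[p]}(N)=0$, and that maps with controlled singularities are always dense. In $W^{1,2}(B^3,S^2)$, the topological singularities can be removed in the weak topology, at the cost of energy concentrating along curves \cite{Be90}.

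Our results follow this pattern, but cutting and pasting is not available. The approximating connections must solve an overdetermined equation, and the obstructions to deforming a holomorphic bundle $P$ on a punctured ball $B^*$ lie in the infinite-dimensional space $H^2(B^*,\ad P)$. For vector bundles one can avoid this space by perturbing a presentation matrix. For orthogonal and exceptional groups there is no such linear description.
\end{enumerate}

The sections are arranged as follows.

Section \ref{sec-simple} treats the holomorphic problem on a ball. We define the simple singularity for any simple group $G$, using the highest root. We prove that every point singularity of a $G$-bundle is a limit of simple ones, and that it is a limit of nonsingular bundles unless $G$ is symplectic (Theorem \ref{thm-hol}). The method is to resolve the singularity by blowing up curves instead of points. The fibers are then one-dimensional, so no obstructions arise, and the singularity is recorded by jumping lines, which can be put in general position.

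Section \ref{sec-strong} passes from bundles to connections. We show that a holomorphic approximation lifts to an approximation of any given admissible HYM connection. This gives the density theorem (Theorem \ref{thm-density}). We also show that the corresponding topological condition is not sufficient in dimensions at least five.

Section \ref{sec-global} concerns projective threefolds. For any connected reductive group, we deform a generically trivial singular bundle to nonsingular bundles, with convergence away from a curve (Theorem \ref{thm-global}). The statement about the Uhlenbeck boundary follows (Corollary \ref{cor-uhlenbeck}).

Three things are not done here. For symplectic groups, we do not determine which individual singularities are limits without bubbling. We do not treat dimension four. In the global theorem we do not remove the hypothesis of generic triviality, although it always holds for vector bundles.

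\subsection*{Notations and conventions}
\begin{itemize}
\item $B\subset\C^3$ is an open ball, $K$ is a compact connected Lie group, and $G$ is its complexification, with Lie algebra $\g$. A \emph{bundle} is a holomorphic principal bundle. We write $P(W)$ for the vector bundle associated with a representation $W$.

\item A \emph{singular bundle} on a threefold is a bundle on the complement of a finite set $\Sigma$. Its associated vector bundles extend across $\Sigma$ as reflexive coherent sheaves \cite{Siu}.

\item If $H\subset G$ is reductive, then $G/H$ is a closed orbit in a representation of $G$. So Hartogs' theorem extends reductions to $H$, and isomorphisms of bundles, across analytic sets of codimension two.

\item $\theta$ is the highest root of a simple factor of $G$, and $\iota:\SL_2\to G$ is the corresponding homomorphism. For every root $\alpha\neq\pm\theta$ we have $\alpha(\theta^\vee)\in\{-1,0,1\}$.

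\item On a ball with a K\"ahler form $\omega$, a $K$-connection $A$ is HYM if $F_A^{0,2}=0$ and $\Lambda F_A=0$. It is \emph{admissible} if it is smooth outside a finite set and has locally finite energy. Local sections of the associated reflexive sheaves then have locally bounded norm \cite[Theorem 2]{BS}.
\end{itemize}

\section{Simple singularities of principal bundles}\label{sec-simple}

\subsection{Main results}
In this section $G$ is simple and simply connected. Put
$$
\Fc_0=\Oc^3/\Oc\cdot(z_1,z_2,z_3).
$$
This sheaf defines an $\SL_2$-bundle on $\C^3\setminus\{0\}$. Away from the axis $z_1=z_2=0$, it is the extension of $\Oc$ by $\Oc$ with \v Cech cocycle $\pm z_3/(z_1z_2)$.

\begin{defi}
A singular point of a $G$-bundle is \emph{simple} if, in suitable local coordinates, the bundle is induced from $\Fc_0$ by $\iota$.
\end{defi}

\begin{defi}
Let $P$ be a bundle on $B\setminus\Sigma$. We say that $P$ is \emph{approximable} by a class of singular bundles if the following holds. Given a ball $B'\Subset B$, a compact set $L\subset\overline{B'}\setminus\Sigma$, an integer $k$ and $\epsilon>0$, the class contains a singular bundle near $\overline{B'}$ which is nonsingular on $L$ and \emph{$\epsilon$-close} to $P$ there. This means that under some smooth isomorphism near $L$, the two $\dbar$-operators differ by less than $\epsilon$ in $C^k(L)$.
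\end{defi}

Nearby members of a holomorphic family are $\epsilon$-close, and approximability is transitive.

\begin{thm}\label{thm-hol}
Let $P$ be a singular $G$-bundle on $B$.
\begin{enumerate}
\item $P$ is approximable by bundles with only simple singularities.
\item If $G$ is not isomorphic to $\Sp_{2m}$ for any $m\geq1$, then $P$ is approximable by nonsingular bundles.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk-hol}
\begin{enumerate}
\item For $G=\SL_2$, part (1) is \cite[Proposition 3.14]{Cb}. For $G=\SL_r$ with $r\geq3$, part (2) also follows by perturbing a presentation matrix.
\item Part (2) is false for $\Sp_{2m}$. The restriction of $\Fc_0$ to $S^5$ is topologically nontrivial \cite[Lemma 3.10]{Cb}, and $\pi_4(\Sp(1))\to\pi_4(\Sp(m))$ is an isomorphism.
\end{enumerate}
\end{rmk}

\subsection{Extending reductions and deformations}
We need two extension lemmas. The second is a form of the bumping argument of Oka--Grauert theory.

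\begin{lem}\label{lem-reduction}
Let $H\subset G$ be complex reductive groups, $P$ a $G$-bundle on a complex manifold $U$, and $\sigma$ a reduction to $H$ over a closed submanifold $C\subset U$. Then $\sigma$ extends to a neighborhood of $C$ in each of the following cases.
\begin{enumerate}
\item[(a)] $C$ is Stein.
\item[(b)] $U=\widehat S\times T$, where $\widehat S$ is the blow-up of a smooth surface at a point, with exceptional curve $E$. Moreover $C=E\times\{t\}$, and the bundle $\sigma(\g/\mathfrak h)$ on $C$ is a sum of line bundles of degrees at least $-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a representation $W$ and a vector $w$ with closed orbit and stabilizer $H$. Then $P/H$ is a closed submanifold of $P(W)$.

We first extend $\sigma$ as a section of $P(W)$. In case (a), this follows from Cartan's Theorem B on a Stein neighborhood of $C$. In case (b), the conormal bundle of $C$ is a sum of copies of $\Oc(1)$ and $\Oc$. The obstructions to extending $\sigma$ to the infinitesimal neighborhoods of $C$ therefore lie in sums of the groups $H^1(C,\sigma(\g/\mathfrak h)(j))$ with $j\geq0$, which vanish. So $\sigma$ extends formally. Grauert's comparison theorem for the blow-down gives a holomorphic section of $P(W)$ near $C$ which equals $\sigma$ on $C$.

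Let $N\subset W$ be an $H$-invariant complement to $\g\cdot w$. The map
$$
P\times^HN\to P(W),\qquad [p,\nu]\mapsto[p,w+\nu],
$$
is a local biholomorphism along the zero section and embeds it as $P/H$. It therefore defines a fiber-preserving retraction of a neighborhood of $P/H$ onto $P/H$. Composing our section with this retraction gives the extension.
\end{proof}

We record two consequences. Applying (a) to the diagonal in $G\times G$ shows that a holomorphic family of bundles on a Stein manifold $C$ is constant near $C\times\{0\}$. Applying (b) with $H=\{1\}$ gives the following.

\begin{cor}\label{cor-descent}
A bundle on $\widehat S\times T$ which is trivial on $E\times\{t\}$ is trivial near this curve, and so descends to the blow-down near its image.
\end{cor}

Since $T$ may include deformation parameters, the descended bundles vary holomorphically in families.

Let $S\to\C^2$ be a finite composition of blow-ups of points over the origin. Let $Y$ be the preimage of $B$ in $S\times\C$. There is a holomorphic map
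$$
\phi:Y\to\PP^1
$$
such that $\phi^{-1}(D)$ is Stein for every open set $D\subsetneq\PP^1$. To construct it, take a relatively very ample line bundle on $S$, and a section $s_0$ which vanishes on no exceptional curve. The zero divisor of $s_0$ is a Stein curve, so the line bundle has a nowhere vanishing section on it. Since $H^1(S,\Oc)=0$, this section lifts to a section $s_1$ on $S$. Put $\phi=s_1/s_0$. It is nonconstant on each compact curve, so the map $Y\to B\times\PP^1$ is finite. This gives the claim.

A \emph{deformation} of a singular bundle $P$ on an open set $U\subset Y$ is a bundle on $\mathcal U\setminus Z$ restricting to $P$ at $t=0$. Here $\mathcal U$ is a neighborhood of $U\times\{0\}$ in $U\times\C$, and $Z$ is an analytic set meeting $U\times\{0\}$ in the singular set of $P$. On a relatively compact subset of $U$, it gives singular bundles $P_t$ for small $t$.

\begin{lem}\label{lem-patch}
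Let $P$ be a singular bundle on $Y$, and $p$ a singular point. Any deformation of $P$ near $p$ agrees, near $(p,0)$, with a deformation on $Y$ which is constant near the other singular points.
\end{lem}

\begin{proof}
Arrange that $\phi(p)=0$, and put $f_0=\phi$. Let $(f_1,\ldots,f_N)$ be a proper embedding of the Stein manifold $\{|\phi|<1\}$ sending $p$ to $0$. Set
$$
U_{-1}=Y,\qquad U_i=\{|f_0|<\epsilon,\ldots,|f_i|<\epsilon\}.
$$
Choose $\epsilon$ so small that the deformation is defined on $U_N$, that $U_N$ contains no other singular point, and that no $|f_i|$ takes a value in $(0,\epsilon]$ at a singular point.

Suppose that the deformation has been constructed on $U_i$. The set $U_{i-1}$ is the union of $U_i$ and $U_{i-1}\cap\{|f_i|>\epsilon/2\}$. Their intersection is Stein and contains no singular point, so the deformation is constant near it. We may therefore glue in the constant deformation on the second set. After $N+1$ steps we reach $Y$.
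\end{proof}

\subsection{Resolution and jumping lines}
Write the coordinates as $(z_1,z_2,y)$, and call $\{z_1=z_2=0\}$ the axis.

\begin{lem}\label{lem-resolution}
Let $P$ be a singular bundle on $B$ whose only singular point on the axis is $0$. There is a modification $Y\to B$ as above such that the pullback of $P$ extends to a bundle near the whole exceptional divisor.
\end{lem}

\begin{proof}
The problem is local at $0$. Choose an embedding $G\subset\SL_r$, and let $\Fc$ be the reflexive extension of $P(\C^r)$. Choose $r$ germs of sections of $\Fc^*$ which are independent at a general point of the axis. They give an exact sequence
$$
0\to\Fc\to\Oc^r\to\Qc\to0.
$$
Shrink to a product $S_0\times D$ of a bidisc and a disc, so that the support of $\Qc$ is finite over $S_0$ and meets the axis at most at $0$. Away from $0$, the sheaf $\Qc$ is the cokernel of a square matrix which is generically invertible on every fiber, so it is flat over $S_0$. Its direct image $M$ on $S_0$ is thus locally free away from the origin.

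Choose point blow-ups $\pi:S\to S_0$ over the origin which make the first nonzero Fitting ideal of $M$ invertible. Then $\pi^*M/\mathrm{torsion}$ is locally free \cite[Lemma 1]{Lip}. Multiplication by $y$ acts on it, so it defines a quotient of $\Oc^r$ on $S\times D$ which is flat over $S$. The kernel $\widetilde\Fc$ is flat over $S$, and its fibers are subsheaves of $\Oc_D^r$. Hence $\widetilde\Fc$ is locally free.

It agrees with the pullback of $\Fc$ outside $\pi^{-1}(0)\times\{0\}$. This set has codimension two, so the reduction to $G$ extends across it.
\end{proof}

By Grothendieck's theorem \cite{Gr}, a $G$-bundle on $\PP^1$ is induced from $\Oc(1)$ by a unique dominant element $\lambda$ of the coroot lattice, called its type. For such a bundle,
$$
h^1(\ad)=\sum_{\alpha>0}\max\{\alpha(\lambda)-1,0\}.
$$
In a family with surjective Kodaira--Spencer map, the locus of each type is a locally closed submanifold with normal space $H^1(\ad)$; see \cite{Ra}.

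\begin{lem}\label{lem-root}
If $\lambda\neq0$, then $h^1(\ad)\geq1$, and equality forces $\lambda=\theta^\vee$.
\end{lem}

\begin{proof}
A nonzero minuscule coweight is not in the coroot lattice, so $\theta(\lambda)\geq2$. Suppose that $h^1(\ad)=1$. Then $\theta(\lambda)=2$, and every other root takes a value at most $1$ on $\lambda$. In rank one this already gives $\lambda=\theta^\vee$.

Otherwise, let $\alpha$ be a simple root with $\alpha(\theta^\vee)>0$. Then $\alpha(\theta^\vee)=1$ and $\theta-\alpha$ is a root, so $\alpha(\lambda)\geq1$. It follows that $\lambda-\theta^\vee$ is dominant. It is killed by $\theta$, so it is zero.
\end{proof}

Now let $Y\to Y'$ be the last blow-up in the construction of $Y$. Its exceptional divisor is $E\times D$, where $E\cong\PP^1$ and $D$ is the intersection of $B$ with the axis.

\begin{lem}\label{lem-jump}
Let $Q$ be a singular bundle on $Y$ which is nonsingular along $E\times D$ and trivial on some $E\times\{y\}$. After shrinking $B$ slightly, there are arbitrarily small deformations of $Q$, constant near its singular points, which descend to singular bundles on $Y'$ whose new singular points are simple.
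\end{lem}

\begin{proof}
\emph{Step 1: general position.} By Lemma \ref{lem-root} and semicontinuity, the set of $y$ for which $Q$ is nontrivial on $E\times\{y\}$ is a proper analytic subset of $D$. After shrinking $B$, it is finite.

Choose $0<a<b$ so that $\{a\leq|\phi|\leq b\}$ contains no singular point. The sets $\{|\phi|<b\}$ and $\{|\phi|>a\}$ restrict to a Stein cover of each $E\times\{y\}$, and their intersection is Stein. So there are sections $\xi_1,\ldots,\xi_N$ of $\ad Q$ on the intersection which span all the groups $H^1(E\times\{y\},\ad Q)$. Let $Q_t$ be obtained by regluing $Q$ with $\exp(\sum t_i\xi_i)$.

The bundles $Q_t|_{E\times\{y\}}$ form a family with surjective Kodaira--Spencer map for small $t$. By Sard's theorem, for almost all such $t$ the disc $D\times\{t\}$ is transverse to the locus of each type. By Lemma \ref{lem-root}, each nontrivial restriction then has type $\theta^\vee$, and the Kodaira--Spencer class of $\partial_y$ is nonzero there. At all other values of $y$, the bundle $Q_t$ descends by Corollary \ref{cor-descent}.

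\emph{Step 2: the local model.} Suppose such a jump occurs at $y=0$. Use local coordinates $(z_1,z_2,y)$ on $Y'$ in which the center of the blow-up is the axis. On $E\times\{0\}$, the bundle is induced by $\iota$ from $\Oc(1)\oplus\Oc(-1)$. The weights of $\theta^\vee$ on $\g/\mathfrak{sl}_2$ lie in $\{-1,0,1\}$. By Lemma \ref{lem-reduction}(b), the bundle is induced from an $\SL_2$-bundle $V$ near $E\times\{0\}$.

Write $E$ also for the exceptional divisor. The restriction of $V(-E)$ to $E\times\{0\}$ is $\Oc(2)\oplus\Oc$. The argument of Lemma \ref{lem-reduction}(b) extends the nowhere vanishing section of the second summand to a neighborhood. This gives
$$
0\to\Oc(E)\to V\to\Oc(-E)\to0.
$$
Expanding in Laurent series on the two standard charts shows that the extension class is $u(y)/(z_1z_2)$ for a holomorphic function $u$. The extension splits at $y=0$, so $u(0)=0$. The Kodaira--Spencer class of $\partial_y$ is $u'(0)$, so $u'(0)\neq0$.

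In the coordinates $(z_1,z_2,u)$, the descended bundle therefore agrees with $\Fc_0$ away from the axis. By Hartogs' theorem they agree away from the origin, and the singularity is simple.
\end{proof}

\subsection{Proof of Theorem \ref{thm-hol}}

\begin{proof}[Proof of part (1)]
By transitivity, it suffices to treat one singular point while leaving the germs at the others unchanged. Choose affine coordinates so that this point is $0$ and the axis contains no other singular point. Fix $B'$, $L$, $k$ and $\epsilon$. We may assume that $L$ meets the axis. Let
$$
Y_n\to\cdots\to Y_1\to Y_0=B
$$
be the blow-ups given by Lemma \ref{lem-resolution}. We will shrink $B$ finitely many times, always keeping $\overline{B'}$ inside it.

Call a singular bundle on $Y_i$ \emph{good} if it has the following properties.
\begin{enumerate}
\item[(i)] Its singular points lie off the exceptional divisor. Each is either simple or one of the other singular points of $P$, with the same germ.
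\item[(ii)] Over a neighborhood of $L$, it is the pullback of a nonsingular bundle which is $\epsilon$-close to $P$.
\end{enumerate}
Property (ii) is preserved by small deformations, by repeated use of Corollary \ref{cor-descent}. The extended pullback of $P$ is a good bundle on $Y_n$.

Let $Q$ be good on $Y_i$, with $i\geq1$. Since $L$ meets the axis, $Q$ satisfies the hypotheses of Lemma \ref{lem-jump}. We obtain a bundle on $Y_{i-1}$ with property (ii) whose new singular points are simple. These may lie on the exceptional divisor of $Y_{i-1}$. Near each of them, deform the bundle by a translation in local coordinates which moves the point off that divisor. Lemma \ref{lem-patch} extends these deformations to $Y_{i-1}$, one point at a time. The result is good on $Y_{i-1}$.

By descending induction there is a good bundle on $Y_0$, as required.
\end{proof}

\begin{proof}[Proof of part (2)]
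Outside type $C_m$, which includes $A_1$ and $B_2$, there is a long root $\alpha$ with $\alpha(\theta^\vee)=1$. The roots $\pm\alpha,\pm\theta,\pm(\theta-\alpha)$ form a closed subsystem of type $A_2$. Thus $\iota$ factors through the standard inclusion $\SL_2\subset\SL_3$, and a simple singularity is induced from $\Fc_0\oplus\Oc$. This is the fiber at $t=0$ of
$$
\Oc^4/\Oc\cdot(z_1,z_2,z_3,t),
$$
whose other fibers are nonsingular $\SL_3$-bundles. By Lemma \ref{lem-patch}, we can remove simple singularities one at a time by small deformations. Part (2) now follows from part (1).
\end{proof}

\section{Strong density of smooth connections}\label{sec-strong}

\subsection{Main results}

\begin{defi}
Let $A$ be an admissible HYM connection on $B$ with singular set $\Sigma$. We call $A$ a \emph{strong limit} if, on every ball $B_0\Subset B$, there are smooth HYM connections $A_j$ such that:
\begin{enumerate}
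\item after bundle identifications over an exhaustion of $B_0\setminus\Sigma$, we have $A_j\to A$ in $C^\infty_{\mathrm{loc}}(B_0\setminus\Sigma)$;
\item $|F_{A_j}|^2\omega^3\to|F_A|^2\omega^3$ as measures on $B_0$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm-density}
For a compact connected semisimple group $K$, the following are equivalent.
\begin{enumerate}
\item $\pi_4(K)=0$.
\item For every K\"ahler form on $B\subset\C^3$, every admissible HYM $K$-connection is a strong limit.
\end{enumerate}
\end{thm}

\begin{rmk}
For a simple simply connected group, $\pi_4(K)=\Z/2$ if $K=\Sp(m)$ with $m\geq1$, and $\pi_4(K)=0$ otherwise \cite{BoS}. So (2) holds for $\SU(r)$ with $r\geq3$, for $\mathrm{Spin}(r)$ with $r\geq7$, and for all five exceptional groups. For these groups, no finite-energy point singularity can be excluded from the limits of smooth solutions by a local argument.
\end{rmk}

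The analytic part of the proof applies to all semisimple groups. In particular, it applies to the $\SU(2)$ singularities smoothed in \cite{Ca}, with any admissible HYM metric.

\begin{prop}\label{prop-lift}
Let $K$ be semisimple and $A$ an admissible HYM $K$-connection on $B$. If its singular $G$-bundle is approximable by nonsingular bundles, then $A$ is a strong limit.
\end{prop}

The theorem does not extend to high dimensions, where the bundle on the link is classified by $\pi_{2n-2}(K)$.

\begin{prop}\label{prop-higher}
Let $n\geq5$ and $r=\binom{n-1}{2}$, so that $\pi_{2n-2}(\SU(r))=0$. There is an admissible HYM $\SU(r)$-connection on $\C^n$, singular only at $0$, which is not a smooth limit, away from $0$, of smooth HYM connections on any ball centered at $0$.
\end{prop}

\subsection{Limits of holomorphic sections}
We set up the proof of Proposition \ref{prop-lift}. Enlarging $B_0$, we may assume that $\Sigma\subset B_0$. Choose a ball $B_1$ with $B_0\Subset B_1\Subset B$. Embed $K\subset\SU(r)$, and let $(V,h)$ be the associated Hermitian holomorphic bundle on $B\setminus\Sigma$, with reflexive extension $\Fc$.

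By hypothesis, there are $G$-bundles near $\overline{B_1}$ whose associated vector bundles $V_j$ converge to $V$. On each compact subset of $\overline{B_1}\setminus\Sigma$ and for large $j$, we regard $V_j$ as $V$ with the operator $\dbar_j=\dbar+a_j$, where $a_j\to0$ smoothly.

The sections of $\Fc$ need not all be limits of sections of $V_j$; see \cite{Ca}. However, only finitely many dimensions are lost.

\begin{lem}\label{lem-sections}
After passing to a subsequence, there is a submodule $\Cc\subset H^0(\overline{B_1},\Fc)$ of finite codimension such that each $s\in\Cc$ is a locally uniform limit, on $B_1\setminus\Sigma$, of holomorphic sections $s_j$ of $V_j$ over $B_1$.
\end{lem}

\begin{proof}
Let $\Omega$ be $B_1$ with small closed balls around the points of $\Sigma$ removed. In dimension three, $\partial\Omega$ satisfies condition $Z(1)$. Hence the domain of the form
$$
q(\alpha)=\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2
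$$
on $V$-valued $(0,1)$-forms embeds compactly in $L^2(\Omega)$ \cite{FK}. Its kernel $\mathcal H$ has finite dimension $m$, and $q$ is bounded below on $\mathcal H^\perp$ by a positive multiple of $\|\alpha\|^2$. The form $q_j$ defined by $\dbar_j$ has the same domain, and $q_j\geq\frac12q-o(1)\|\cdot\|^2$. So there is $c>0$ such that $q_j(\alpha)\geq c\|\alpha\|^2$ on $\mathcal H^\perp$ for large $j$.

Let $E_j$ be the spectral subspace of $\dbar_j^*\dbar_j$, acting on sections, for the interval $(0,c)$. The operator $\dbar_j$ is injective on $E_j$, and each nonzero $\alpha\in\dbar_jE_j$ satisfies $q_j(\alpha)<c\|\alpha\|^2$. Therefore $\dim E_j\leq m$. Pass to a subsequence along which orthonormal bases of the $E_j$ converge weakly, with limits $e_1,\ldots,e_{m'}$.

Let $s\in H^0(\overline{B_1},\Fc)$ be orthogonal to these limits. Its component in $E_j$ tends to zero. Its spectral component in $[c,\infty)$ also tends to zero, since $\|\dbar_js\|\to0$. So its projection $s_j$ to $\ker\dbar_j$ converges to $s$ in $L^2(\Omega)$, and hence smoothly on compact subsets of $\Omega$.

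By Hartogs' theorem, $s_j$ extends to a section of $V_j$ on $B_1$. Every point of $B_1\setminus\Sigma$ lies on a closed holomorphic disc which avoids $\Sigma$ and has boundary in $\Omega$. Near such a disc the curvatures of $(\dbar_j,h)$ are uniformly bounded, so the maximum principle bounds $s_j$ there. Montel's theorem and unique continuation give $s_j\to s$ on $B_1\setminus\Sigma$.

The set $\Cc$ of all sections which are limits in this sense is a module, and we have shown that its codimension is at most $m$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Proposition \ref{prop-lift}]
By Donaldson's solution of the Dirichlet problem \cite{Do}, there is a metric $h_j$ on $V_j|_{\overline{B_0}}$ with
$$
\Lambda F_{h_j}=0,\qquad h_j=h\ \text{ on }\partial B_0.
$$
It is the limit of a heat flow. The flow can be run among reductions of the $G$-bundle to $K$, so $h_j$ comes from such a reduction. In particular $\det(h^{-1}h_j)=1$, and
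$$
u_j=\log\Bigl(\frac1r\tr(h^{-1}h_j)\Bigr)
$$
is nonnegative and vanishes exactly where $h_j=h$. We show that $u_j\to0$.

\emph{Step 1: a logarithmic bound.} The quotient $H^0(\overline{B_1},\Fc)/\Cc$ is killed by a nonzero polynomial in each coordinate. The cokernel of $\Fc\otimes\Fc^*\to\mathcal End(\Fc)$ is supported on $\Sigma$. By Cartan's theorems, there are therefore finitely many polynomials $p_\nu$, with finite common zero set, such that
$$
p_\nu\cdot\id=\sum_a s^{\nu a}\otimes\tau_{\nu a},\qquad s^{\nu a}\in\Cc,\quad\tau_{\nu a}\in H^0(\overline{B_1},\Fc^*).
$$
Let $\Sigma'\supset\Sigma$ be the set of their common zeros in $\overline{B_0}$, and let $d$ be the distance to $\Sigma'$. Then $\max_\nu|p_\nu|\geq c\,d^N$ on $\overline{B_0}$ for some $c,N>0$.

The functions $|s_j^{\nu a}|^2_{h_j}$ are subharmonic on $B_0$, and their boundary values converge. So they are uniformly bounded. The functions $|\tau_{\nu a}|_h$ are bounded because $A$ is admissible.

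Fix a compact set $L\subset\overline{B_0}\setminus\Sigma'$. On $L$, the operators $\sum_as_j^{\nu a}\otimes\tau_{\nu a}$ converge uniformly to $p_\nu\cdot\id$. For large $j$, every vector $v$ over $L$ can thus be written, for a suitable $\nu$, as
$$
v=\sum_a\tau_{\nu a}(v')\,s_j^{\nu a},\qquad|v'|_h\leq2c^{-1}d^{-N}|v|_h.
$$
It follows that
\begin{equation}\label{eq-log}
u_j\leq C-2N\log d\quad\text{on }L\text{ for large }j,
\end{equation}
where $C$ and $N$ do not depend on $L$.

\emph{Step 2: convergence.} The mean curvature of $(\dbar_j,h)$ tends to zero on compact subsets of $\overline{B_0}\setminus\Sigma$. The standard inequality for two metrics on a holomorphic bundle gives $\Delta u_j\geq-o(1)$ there.

Let $\Gamma$ be the sum of the positive Green functions of $B_1$ with poles in $\Sigma'$. It grows like $d^{-4}$. Given $\eta>0$, for all small $\delta$ we have $\eta\Gamma\geq C-2N\log d$ on $\{d=\delta\}$. Since $u_j=0$ on $\partial B_0$, the maximum principle and \eqref{eq-log} give
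$$
u_j\leq\eta\Gamma+o(1)\quad\text{on }\overline{B_0}\cap\{d\geq\delta\}.
$$
Hence $u_j\to0$ locally uniformly off $\Sigma'$. Applying the maximum principle near the points of $\Sigma'\setminus\Sigma$ gives the same conclusion off $\Sigma$.

Interior estimates for HYM metrics \cite[Proposition 1]{BS} now show that $h_j\to h$ in $C^\infty_{\mathrm{loc}}(B_0\setminus\Sigma)$. The $G$-valued gauge transformations $(h^{-1}h_j)^{1/2}$ identify the $K$-bundles. Under these identifications, the Chern connections $A_j$ converge to $A$.

\emph{Step 3: energy.} For HYM connections, $|F|^2\omega^3$ is a fixed multiple of $\tr(F\wedge F)\wedge\omega$. On a small ball $B_\delta$ about $x\in\Sigma$, write $\omega=d\beta$ with $|\beta|\leq C|z-x|$. Stokes' theorem gives
$$
\int_{B_\delta}\tr(F_{A_j}^2)\wedge\omega=\int_{\partial B_\delta}\tr(F_{A_j}^2)\wedge\beta\longrightarrow\int_{\partial B_\delta}\tr(F_A^2)\wedge\beta.
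$$
Because $A$ has finite energy, $\rho\int_{\partial B_\rho}|F_A|^2\to0$ along a sequence $\rho\to0$. The limit above therefore equals $\int_{B_\delta}\tr(F_A^2)\wedge\omega$. So no energy concentrates at $x$, and the energy measures converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-density}]
The complement of a finite set in $B$ is $2$-connected. Bundles with connection on it thus lift to the universal cover of $K$, and we may treat each simple factor separately. If $\pi_4(K)=0$, no factor is symplectic. Then (2) follows from Theorem \ref{thm-hol} and Proposition \ref{prop-lift}.

Suppose that $\Sp(m)$ is a factor. Pull back the Fubini--Study connection on $T\PP^2$ to $\C^3\setminus\{0\}$ and remove its central part. This gives an admissible HYM $\SU(2)$-connection on $\Fc_0$ for the Euclidean metric. The induced $K$-bundle is nontrivial on $S^5$ by Remark \ref{rmk-hol}, so this connection is not a strong limit.
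\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-higher}]
Let $V$ be the pullback of $\Omega^2_{\PP^{n-1}}$ to $\C^n\setminus\{0\}$, with the homogeneous connection minus its central part. This connection is admissible and HYM.

On a sphere $S^{2n-1}$, the Kohn Laplacian has compact resolvent in degrees $1\leq q\leq n-2$ \cite{FK}, which include $q=1,2,3$. Decomposing under the circle action identifies its kernel for $V$ with
$$
\bigoplus_{k\in\Z}H^q(\PP^{n-1},\Omega^2(k)).
$$
By Bott's formula, this is $0$, $\C$, $0$ for $q=1,2,3$.

Suppose that holomorphic bundles $V_j$ on a ball converge to $V$ near a smaller sphere. Compare quadratic forms as in Lemma \ref{lem-sections}. For large $j$, the Kohn Laplacian of $V_j$ is bounded below by some $c>0$ in degrees $1$ and $3$, and has an eigenform $\alpha$ of degree $2$ with eigenvalue less than $c$. The forms $\dbar_b\alpha$ and $\dbar_b^*\alpha$ satisfy the same eigenvalue equation, so they vanish. Thus the degree two Kohn--Rossi cohomology of $V_j$ is nonzero.

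But $V_j$ is holomorphically trivial on the ball, so this cohomology is a sum of groups $H^2(\PP^{n-1},\Oc(k))=0$. This is a contradiction.
\end{proof}

\section{The Uhlenbeck boundary on projective threefolds}\label{sec-global}

\subsection{Main results}
In this section $X$ is a smooth projective threefold and $G$ is any connected reductive group. Bundles are algebraic.

\begin{thm}\label{thm-global}
Let $P$ be a $G$-bundle on the complement of a finite set $\Sigma\subset X$, which is trivial on some nonempty Zariski open set. There are a complete intersection curve $Y\supset\Sigma$ and a $G$-bundle $\Pc$ on $(X\setminus Y)\times\A^1$ such that $\Pc_0\cong P|_{X\setminus Y}$, and such that $\Pc_t$ extends to a $G$-bundle on $X$ for every $t\neq0$.
\end{thm}

Fix a polarization of $X$ and a K\"ahler metric in its class.

\begin{cor}\label{cor-uhlenbeck}
Let $\Fc$ be a slope stable reflexive sheaf on $X$. There is a sequence of stable vector bundles on $X$, with fixed Chern classes and determinant $\det\Fc$, whose HYM connections converge smoothly away from a curve, modulo gauge, to the admissible HYM connection on $\Fc$.

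More generally, let $P$ be as in Theorem \ref{thm-global}, and let $\Fc$ be the reflexive extension of $P(W)$ for a representation $W$. If $\Fc$ is slope stable, the bundles may be taken to be $\Pc_t(W)$ with $t\to0$.
\end{cor}

\begin{rmk}
\begin{enumerate}
\item No deformation-theoretic condition is imposed on $\Fc$, and none on the canonical class of $X$. In particular, the corollary applies to Calabi--Yau threefolds.
\item The curve cannot be omitted. In rank two, every point with odd local third Chern class must lie on it \cite[Corollary 3.6]{Cb}. The corollary shows that every stable sheaf with such points nevertheless occurs in the Uhlenbeck boundary.
\item Generic triviality is automatic for $\GL_r$, $\SL_r$ and $\Sp_{2m}$.
\item For $G=\SL_2$, the cocycle \eqref{eq-xi} below is the one defining Ferrand's double structure on a curve \cite{Fe}. Double structures were used in \cite{BP} to construct bundles on threefolds. The passage to general $G$ follows Kostant's cascade of highest roots.
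\end{enumerate}
\end{rmk}

\subsection{Absorbing poles along a curve}
Let $f_1,f_2$ be a regular sequence of holomorphic germs on a complex manifold. A holomorphic map $\gamma:\{f_1f_2\neq0\}\to G$ defines a bundle on the complement of $\{f_1=f_2=0\}$, by gluing trivial bundles on $\{f_1\neq0\}$ and $\{f_2\neq0\}$. We call $\gamma$ \emph{removable} if this bundle extends across $\{f_1=f_2=0\}$. This property is unchanged if $\gamma$ is replaced by $g_1\gamma g_2^{-1}$, where $g_i$ is holomorphic on $\{f_i\neq0\}$.

\begin{lem}\label{lem-small}
Let $\zeta_1,\zeta_2$ be holomorphic $\g$-valued germs, and let $N>2p$. Then
$$
\exp\Bigl(\frac{f_1^N\zeta_1+f_2^N\zeta_2}{(f_1f_2)^p}\Bigr)
$$
is removable.
\end{lem}

\begin{proof}
By pullback, it suffices to consider the universal case on $\C^2\times\g^2$, where $f_1,f_2,\zeta_1,\zeta_2$ are the coordinates. Blow up the origin of $\C^2$. The exponent is holomorphic on the intersection of the two standard charts, and it vanishes along the exceptional divisor because $N>2p$. The cocycle therefore defines a bundle on the blow-up which is trivial on the exceptional curves. This bundle descends by Corollary \ref{cor-descent}.
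\end{proof}

Grade $\g=\bigoplus_{i=-2}^2\g_i$ by the weights of $\theta^\vee$. Let $e,h,f$ be the standard basis of the corresponding $\mathfrak{sl}_2$, so that $\g_2=\C e$.

\begin{lem}\label{lem-absorb}
Let $v$ be a $(\g_1\oplus\g_2)$-valued function such that $(f_1f_2)^pv$ is holomorphic. Let $N>2p$, put $x=f_1^N$ and $y=f_2^N$, and set
\begin{equation}\label{eq-xi}
\xi=\frac{a}{x^2y}+\frac{b}{xy^2},
\end{equation}
where $a,b$ are holomorphic germs, at least one of which is a unit. Then $\exp(v)\exp(\xi e)$ is removable.
\end{lem}

\begin{proof}
Suppose that $a$ is a unit. Put $s_1=x^2$ and $s_2=(bx-ay)/a^2$, and define
$$
g_1=\begin{pmatrix}s_1&0\\ s_2&x^{-2}\end{pmatrix},\qquad
g_2=\begin{pmatrix}s_1&(ay+bx)/y^2\\ s_2&b^2/(a^2y^2)\end{pmatrix}.
$$
These matrices have determinant one, $g_i$ is holomorphic on $\{f_i\neq0\}$, and
$$
g_2=g_1\begin{pmatrix}1&\xi\\0&1\end{pmatrix}.
$$
If $b$ is a unit, exchange the roles of the two charts and replace $\xi$ by $-\xi$. In both cases $\exp(\xi e)=g_1^{-1}g_2$, and the common first column $(s_1,s_2)$ of $g_1$ and $g_2$ has entries in the ideal $(x,y)$.

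Regard $g_1,g_2$ as $G$-valued by means of $\iota$. Then
$$
g_1\exp(v)\exp(\xi e)\,g_2^{-1}=\exp(\Ad(g_1)v).
$$
Write $v=v_1+v_2e$ with $v_1\in\g_1$. Nonzero elements of $\g_1$ and $\g_2$ are highest weight vectors for $\mathfrak{sl}_2$. So only the first column of $g_1$ enters, and
$$
\Ad(g_1)v=s_1v_1+s_2[f,v_1]+v_2\,(s_1^2e-s_1s_2h-s_2^2f).
$$
This has the form required in Lemma \ref{lem-small}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm-global} and Corollary \ref{cor-uhlenbeck}}

\begin{proof}[Proof of Theorem \ref{thm-global}]
Fix a Borel subgroup $T\ltimes U$ of $G$, with $T$ a maximal torus. Since $P$ is generically trivial and the flag variety is proper, $P$ reduces to $T\ltimes U$ outside a closed set of codimension two. Choose an ample line bundle $M$ and sections $f_1,f_2$ such that $Y=\{f_1=f_2=0\}$ is a curve containing this set and $\Sigma$.

The induced $T$-bundle extends to a $T$-bundle $\Tc$ on $X$. The sets $X_i=\{f_i\neq0\}$ are affine, so on each of them the reduction is induced from $\Tc$. Thus $P|_{X\setminus Y}$ is obtained from $\Tc\times^TG$ by regluing with a section $n$ of the group scheme $\Tc\times^TU$ over $X_{12}=X_1\cap X_2$.

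It suffices to prove the following claim.

\smallskip
\emph{For every such $n$ there is a section $n_t$ over $X_{12}\times\A^1$, with $n_0=n$, such that the bundle glued by $n_t$ extends to $X$ for all $t\neq0$.}
\smallskip

We use induction on the semisimple rank of $G$. There is nothing to prove if $G=T$. Otherwise, let $L$ be the centralizer of $\theta^\vee$. It is connected and reductive, and has smaller semisimple rank. Positive roots are nonnegative on $\theta^\vee$, so
$$
U=(U\cap L)\ltimes\exp(\g_1\oplus\g_2).
$$
Write $n=m\exp(v)$ accordingly. Apply the induction hypothesis to $L$ and $m$. We obtain $m_t$, which defines an $L$-bundle $R$ on $(X\setminus Y)\times\A^1$ such that $R_t$ extends to $X$ for $t\neq0$.

Using the identification of $R$ with $\Tc\times^TL$ over $X_2$, regard $v$ as a section of $R(\g_1\oplus\g_2)$ over $X_{12}\times\A^1$. For some $p$, the section $(f_1f_2)^pv$ is regular on $(X\setminus Y)\times\A^1$. For each $t\neq0$, it then extends across $Y$ by Hartogs' theorem.

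The group $U\cap L$ acts trivially on $\g_2$, so $R(\g_2)$ is the line bundle $\Lambda=\Tc(\g_2)$ for all $t$. Choose $N>2p$ so large that $\Lambda\otimes M^{3N}$ is globally generated. Since $Y$ is a curve, this line bundle has two sections $a,b$ with no common zero on $Y$. Formula \eqref{eq-xi} defines a section $\xi$ of $\Lambda$ over $X_{12}$. Put
$$
n_t=m_t\exp(v)\exp(t\xi).
$$
Then $n_0=n$.

Fix $t\neq0$ and a point of $Y$, and trivialize $R_t$ and $M$ near this point. In these trivializations, the bundle glued by $n_t$ is given by a cocycle as in Lemma \ref{lem-absorb}, with $ta,tb$ in place of $a,b$. So it extends locally. The local extensions glue by Hartogs' theorem. The resulting holomorphic bundle on $X$ is algebraic by GAGA. This proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-uhlenbeck}]
The first assertion is the case of the second in which $P$ is the frame bundle of $\Fc$ and $W$ is the standard representation.

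Let $\Ec$ be the reflexive extension of $\Pc(W)$ to $X\times\A^1$. It is flat over $\A^1$, its fibers are torsion-free, and all but finitely many of them are reflexive. Two reflexive sheaves which agree outside a curve are isomorphic. Hence $\Ec_0^{**}\cong\Fc$, and $\Ec_t$ is the extended vector bundle $\Pc_t(W)$ for all small $t\neq0$. The determinant is constant, since the regluing is unipotent. The sheaf $\Ec_0$ is slope stable, so $\Ec_t$ is slope stable for small $t$ \cite{Ma}.

We now use the continuity theorem of Greb, Sibley, Toma and Wentworth \cite[Theorem 1.2 and Section 1.4]{GSTW}. It states, in particular, that if stable bundles with fixed determinant degenerate flatly to a slope stable torsion-free sheaf $\Ec_0$, then their HYM connections converge in the Uhlenbeck topology. The limit consists of the admissible connection on $\Ec_0^{**}$ and the codimension-two cycle of $\Ec_0^{**}/\Ec_0$. Here this cycle and the singular set of $\Fc$ both lie in $Y$, so the convergence is smooth away from $Y$.
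\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, Geometry and Analysis on Complex Manifolds, World Scientific, 1994, 39--50.

\bibitem{BP} C. B\u{a}nic\u{a} and M. Putinar, \emph{On complex vector bundles on projective threefolds}, Invent. Math. \textbf{88} (1987), 427--438.

\bibitem{Be90} F. Bethuel, \emph{A characterization of maps in $H^1(B^3,S^2)$ which can be approximated by smooth maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{7} (1990), 269--286.

\bibitem{Be91} F. Bethuel, \emph{The approximation problem for Sobolev maps between two manifolds}, Acta Math. \textbf{167} (1991), 153--206.

\bibitem{BoS} R. Bott and H. Samelson, \emph{Applications of the theory of Morse to symmetric spaces}, Amer. J. Math. \textbf{80} (1958), 964--1029.

\bibitem{Ca} X. Chen, \emph{Point singularities and bubbling in degenerations of rank-two bundles on threefolds}, arXiv:2606.25110.

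\bibitem{Cb} X. Chen, \emph{Point singularities and local third Chern classes for rank-two torsion-free sheaves on threefolds}, arXiv:2607.01402.

\bibitem{Do} S. K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. \textbf{8} (1992), 89--122.

\bibitem{DS} S. K. Donaldson and E. Segal, \emph{Gauge theory in higher dimensions, II}, Surv. Differ. Geom. \textbf{16} (2011), 1--41.

\bibitem{DT} S. K. Donaldson and R. P. Thomas, \emph{Gauge theory in higher dimensions}, The Geometric Universe, Oxford Univ. Press, 1998, 31--47.

\bibitem{Fe} D. Ferrand, \emph{Courbes gauches et fibr\'es de rang $2$}, C. R. Acad. Sci. Paris S\'er. A \textbf{281} (1975), 345--347.

\bibitem{FK} G. B. Folland and J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Stud. 75, Princeton Univ. Press, 1972.

\bibitem{GSTW} D. Greb, B. Sibley, M. Toma and R. Wentworth, \emph{Complex algebraic compactifications of the moduli space of Hermitian Yang--Mills connections on a projective manifold}, Geom. Topol. \textbf{25} (2021), 1719--1818.

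\bibitem{Gr} A. Grothendieck, \emph{Sur la classification des fibr\'es holomorphes sur la sph\`ere de Riemann}, Amer. J. Math. \textbf{79} (1957), 121--138.

\bibitem{Lip} J. Lipman, \emph{On the Jacobian ideal of the module of differentials}, Proc. Amer. Math. Soc. \textbf{21} (1969), 422--426.

\bibitem{Ma} M. Maruyama, \emph{Openness of a family of torsion free sheaves}, J. Math. Kyoto Univ. \textbf{16} (1976), 627--637.

\bibitem{Ra} A. Ramanathan, \emph{Deformations of principal bundles on the projective line}, Invent. Math. \textbf{71} (1983), 165--191.

\bibitem{Siu} Y.-T. Siu, \emph{Extending coherent analytic sheaves}, Ann. of Math. \textbf{90} (1969), 108--143.

\bibitem{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. \textbf{151} (2000), 193--268.

\end{thebibliography}
\end{document}
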